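\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Gram}{Gram}

\title{A Cheeger-Gromoll Theorem in Positive Characteristic}
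\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

Fix an algebraically closed field $k$ of characteristic $p>0$. Varieties are integral, and $\pi_1$ denotes the \'etale fundamental group. The model for this paper is a consequence of the splitting theorem in Riemannian geometry and the solution of the Calabi conjecture (see \cite{CG} and \cite{Yau}):

\begin{theorem}[Cheeger-Gromoll, Yau]\label{classical}
Every smooth complex projective variety with trivial canonical bundle has a finite \'etale cover which maps onto an abelian variety by a morphism inducing an isomorphism of fundamental groups.
\end{theorem}

In characteristic $p$, the link between coherent sheaves and topology is the Frobenius map $F$. The Riemann-Hilbert correspondence of Bhatt and Lurie \cite{BL} describes the $p$-torsion \'etale sheaves on a variety $X$ as Frobenius modules, and it takes the constant sheaf to the perfection $\calO_X^{1/p^\infty}$. One would like to read the topology of $X$ from the structure of this module. The most basic condition on it is that it contain $\calO_X$ as a direct summand: that is, that $X$ be {\it Frobenius split} in the sense of \cite{MR}. This holds for weakly ordinary Calabi-Yau varieties, for example. We will show that this one condition determines the fundamental group up to finite index:

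\begin{theorem}\label{main}
Let $X$ be a normal projective variety over $k$ which is Frobenius split. Then there exist a connected finite \'etale cover $X' \to X$, an ordinary abelian variety $A$, and a morphism $f: X' \to A$ with $f_*\calO_{X'} = \calO_A$ which induces an isomorphism
$$ \pi_1(X') \xrightarrow{\ \sim\ } \pi_1(A).$$
In particular, $\pi_1(X)$ has an open subgroup isomorphic to $\Z_p^{m} \times \prod_{\ell \neq p} \Z_\ell^{2m}$, for some $m \leq \dim X$.
\end{theorem}

There is no hypothesis on $p$, on the dimension, or on the canonical class, and $X$ need not be smooth or $\mathbf{Q}$-Gorenstein. We also obtain a version for the regular locus of a strongly $F$-regular variety (Corollary \ref{regular}), and a positivity theorem for the cotangent bundle of any smooth projective variety with large fundamental group (Theorem \ref{large}).

\subsection{Outline}

In \S\ref{overview}, we reduce Theorem \ref{main} to finding a smooth Frobenius split variety $Y$ with numerically flat cotangent bundle which carries the fundamental group of a cover of $X$.

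In \S\ref{jets}, we study a fixed ample line bundle in a tower of \'etale covers. We prove that its Seshadri constants are unbounded unless some curve lifts to the whole tower (Theorem \ref{seshadri}). The input is that the Frobenius modules attached to \'etale covers satisfy a uniform vanishing theorem.

In \S\ref{field}, we construct the function field $K$ of $Y$. Let $m$ be its transcendence degree, and let $K_\infty$ be the extension of $K$ given by the \'etale covers of $X$. Using \S\ref{jets}, we find a single divisor $D$ with the following property: for every power $q$ of $p$, the $q$th roots of the functions in $K_\infty$ with poles bounded by $D$ span $K_\infty^{1/q}$ over $K_\infty$.

The main step is in \S\ref{disc}. The splitting defines a symmetric bilinear form on $K_\infty^{1/q}$. At a divisorial valuation, the roots above span a lattice of rank $q^m$ whose discriminant has valuation $O(q^{m-1})$. We compare different values of $q$ and find that such a bound is possible only if all these lattices are self-dual (Theorem \ref{selfdual}).

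In \S\ref{final}, we define $Y$ by the linear system of $D$. Self-duality shows that $\calO_Y^{1/p}$ is locally free, so that $Y$ is smooth, and it also gives the other properties of $Y$. We use neither resolution of singularities nor the minimal model program.

\subsection{The Work of Patakfalvi-Zdanowicz}

In \cite{PZ}, Patakfalvi and Zdanowicz prove a weak Beauville-Bogomolov decomposition for Frobenius split varieties with numerically trivial canonical class. They deduce that a smooth variety $X$ of this kind has virtually abelian fundamental group when its augmented irregularity is at least $\dim X-2$. They also observe that the general case requires ruling out groups such as free pro-$p$ groups (see \cite[\S 12.1]{PZ}). Theorem \ref{main} settles the general case. Earlier, Ejiri \cite{Ejiri} showed that the Albanese morphism of a Frobenius split variety is a fibration onto an ordinary abelian variety. These results analyze a given Albanese variety. Our task is to produce one from the assumption that the fundamental group is infinite.

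\subsection{The Work of Mehta-Srinivas}

Mehta and Srinivas \cite{MS} proved that a smooth projective Frobenius split variety with trivial tangent bundle is an \'etale quotient of an ordinary abelian variety. Ejiri and Yoshikawa \cite{EY} weakened ``trivial'' to ``numerically flat.'' We quote the latter result (Theorem \ref{ey}). The argument of \cite{MS} lifts to characteristic zero, so our proof depends indirectly on Yau's theorem. It is applied only to $Y$, and $X$ is never lifted.

\subsection{Other Related Works}

The field $K$ is the function field of the Shafarevich variety of Campana \cite{Campana} and Koll\'ar \cite{KollarShaf}, and \S\ref{shaf} repeats their construction in our setting. Over the complex numbers, the growth of Seshadri constants in covers was studied by G.~Di Cerbo and L.~Di Cerbo \cite{DD}. The relation between Seshadri constants and Frobenius powers of a maximal ideal appears in \cite{MuS}. The proof of Lemma \ref{vanishing} follows Fujita \cite{Fujita}, and the idea of bounding the tangent bundle by means of jets goes back to Demailly \cite{Demailly}. Theorem \ref{selfdual} is similar in spirit to the theorem that a local ring of $F$-signature one is regular \cite{HL}.

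\section{Overview}\label{overview}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

In this section we fix notation, state the result that we will actually prove (Theorem \ref{reduction}), and derive Theorem \ref{main} and some corollaries from it.

\subsection{Splittings and Towers}

We always write $q = p^e$ and $q' = p^{e'}$, with $e, e' \geq 1$. For a variety $X$, we identify $F^e_*\calO_X$ with $\calO_X^{1/q}$.

\begin{definition}
A {\it splitting} of $X$ is an $\calO_X$-linear map $\tau: \calO_X^{1/p} \to \calO_X$ with $\tau(1) = 1$. We say that $X$ is {\it Frobenius split} if it has a splitting.
\end{definition}

\begin{notation}
Iterating a splitting $\tau = \tau_1$ gives $\calO_X$-linear maps $\tau_e: \calO_X^{1/q} \to \calO_X$, which satisfy
\begin{equation}\label{iterate}
\tau_{e+e'}(x^{1/qq'}) = \tau_e\big( \tau_{e'}(x^{1/q'})^{1/q} \big).
\end{equation}
If $X' \to X$ is \'etale, then $\calO_{X'}^{1/q}$ is the pullback of $\calO_X^{1/q}$. Hence $\tau$ induces a splitting of $X'$, which commutes with the automorphisms of $X'$ over $X$. We use the symbol $\tau_e$ on all such covers, and also on their function fields.
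\end{notation}

\begin{example}\label{cy}
Let $X$ be smooth and projective of dimension $d$, with trivial canonical bundle. By Serre duality, $X$ is Frobenius split if and only if $F$ is nonzero on $\mathrm{H}^d(X, \calO_X)$. By the Artin-Schreier sequence, this is equivalent to $\mathrm{H}^d(X, \F_p) \neq 0$.
\end{example}

\begin{notation}\label{tower}
Let $X$ be a normal projective variety. Since $\pi_1(X)$ is topologically finitely generated, there is a cofinal sequence
$$X = X_0 \leftarrow X_1 \leftarrow X_2 \leftarrow \cdots$$
of connected finite Galois \'etale covers. We write $L_n$ for the function field of $X_n$, and put $L = L_0$ and $L_\infty = \bigcup L_n$. We say that a morphism $W \to X$ is {\it liftable} if it factors through every $X_n$.
\end{notation}

\subsection{Reduction to Flat Varieties}

A vector bundle on a projective variety is {\it numerically flat} if it is nef and has numerically trivial determinant. Equivalently, both the bundle and its dual are nef.

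\begin{theorem}[Mehta-Srinivas \cite{MS}, Ejiri-Yoshikawa \cite{EY}]\label{ey}
Let $Y$ be a smooth projective Frobenius split variety over $k$ whose tangent bundle is numerically flat. Then there is a finite \'etale cover $A \to Y$, where $A$ is an ordinary abelian variety.
\end{theorem}

Sections \ref{jets} through \ref{final} are devoted to the following:

\begin{theorem}\label{reduction}
Let $X$ be a normal projective Frobenius split variety over $k$. After replacing $X$ by a connected finite \'etale cover, there is a morphism $f: X \to Y$ with the following properties:
\begin{itemize}
\item[$(a)$] The variety $Y$ is smooth, projective, and Frobenius split, and $\Omega^1_Y$ is numerically flat.
\item[$(b)$] We have $f_*\calO_X = \calO_Y$, and $\pi_1(X) \to \pi_1(Y)$ is an isomorphism.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{reduction}]
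Choose $A \to Y$ as in Theorem \ref{ey}, and take $X' = X \times_Y A$.
\end{proof}

\subsection{Consequences}

Theorem \ref{main} immediately gives a finiteness criterion. It applies in particular to the Calabi-Yau varieties of Example \ref{cy}.

\begin{corollary}
Let $X$ be a normal projective Frobenius split variety. If no connected finite \'etale cover of $X$ maps onto a nonzero abelian variety, then $\pi_1(X)$ is finite.
\end{corollary}

It also describes the Frobenius modules which correspond to local systems.

\begin{corollary}
In the situation of Theorem \ref{main}, let $\calE$ be a vector bundle on $X'$ with $F^{e*}\calE \simeq \calE$ for some $e \geq 1$. Then $\calE$ is the pullback of an iterated extension of torsion line bundles on $A$.
\end{corollary}

\begin{proof}
By \cite[Proposition 4.1.1]{Katz}, the bundle $\calE$ is associated to a representation of $\pi_1(X') = \pi_1(A)$ over $\F_q$. Its image is finite and abelian, so it is triangularizable over $k$.
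\end{proof}

\begin{corollary}\label{regular}
Let $X$ be a projective Frobenius split variety whose local rings are strongly $F$-regular. Then $\pi_1(X_{\mathrm{reg}})$ has an open abelian subgroup.
\end{corollary}

\begin{proof}
By \cite{BCGST}, there is a normal variety $\widetilde X$ and a finite surjection $\widetilde X \to X$, \'etale in codimension one, for which $\pi_1(\widetilde X_{\mathrm{reg}}) \simeq \pi_1(\widetilde X)$. Let $U \subseteq \widetilde X$ be the preimage of $X_{\mathrm{reg}}$. By purity, $U$ is \'etale over $X_{\mathrm{reg}}$ and $\pi_1(U) \simeq \pi_1(\widetilde X_{\mathrm{reg}})$. The induced splitting of $U$ extends to $\widetilde X$ by normality. Now apply Theorem \ref{main} to $\widetilde X$.
\end{proof}

\section{Jets in \'Etale Towers}\label{jets}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

In this section, we show that an ample line bundle separates more and more jets as one climbs a tower of \'etale covers, unless a liftable curve prevents this. We then translate separation of jets into positivity of the cotangent bundle. No splitting is used, and the ground field is any algebraically closed field of characteristic $p$. We use the same symbol for a line bundle and for its pullback to a cover.

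\subsection{Uniform Vanishing}

\begin{lemma}\label{vanishing}
Let $Z$ be a projective variety with an ample line bundle $\calO(1)$, and let $\calG$ be a coherent sheaf on $Z$. There is an integer $r_0$ such that $\mathrm{H}^i(Z, \calG \otimes \calE(r)) = 0$ for all $i > 0$, all $r \geq r_0$, and all vector bundles $\calE$ with $F^*\calE \simeq \calE$.
\end{lemma}

\begin{proof}
Say that $\calG$ is {\it $i$-good} if the assertion holds in degree $i$. We argue by descending induction on $i \geq 1$, so assume that all coherent sheaves are $(i+1)$-good. Then $i$-good sheaves are closed under twists, extensions, and quotients. By d\'evissage, it suffices to treat sheaves on a closed subvariety $W$, assuming that sheaves with support of smaller dimension are $i$-good. Every coherent sheaf on $W$ receives a generically surjective map from a finite sum of twists of the dualizing sheaf $\omega_W$. It is therefore enough to treat $\omega_W$.

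The trace map $F_*\omega_W \to \omega_W$ is generically surjective, so its cokernel is $i$-good and its kernel is $(i+1)$-good. Hence there is an $r_0 \geq 1$, independent of $\calE$, such that
$$ \mathrm{H}^i(\omega_W \otimes \calE(pr)) \simeq \mathrm{H}^i(F_*\omega_W \otimes \calE(r)) \to \mathrm{H}^i(\omega_W \otimes \calE(r))$$
is surjective for $r \geq r_0$. Iterate, and apply Serre vanishing.
\end{proof}

\subsection{Seshadri Constants}

Let $H$ be an ample line bundle on a projective scheme $Z$, and let $z$ be a closed point. The {\it Seshadri constant} $\epsilon(H,z)$ is the infimum of $(H \cdot C)/\mult_z C$ over integral curves $C$ through $z$.

\begin{remark}\label{separate}
Suppose that $z$ is a smooth point and that $\epsilon(H,z) > R$ for an integer $R>0$. Then the map $\mathrm{H}^0(Z, H^j) \to H^j \otimes \calO_Z/\fm_z^{jR}$ is surjective for $j \gg 0$. Indeed, if $E$ is the exceptional divisor of the blowup at $z$, then $H(-RE)$ is ample and Serre vanishing applies (see \cite[\S 5.1]{Laz}).
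\end{remark}

\begin{theorem}\label{seshadri}
Let $Z$ be a projective variety with an ample line bundle $H$. Let $Z \leftarrow Z_1 \leftarrow Z_2 \leftarrow \cdots$ be finite \'etale maps, with $Z_n$ not necessarily connected, and let $z_n \in Z_n$ lie over a closed point $z \in Z$. If the numbers $\epsilon(H, z_n)$ are bounded, then there is a nonconstant map from a smooth connected projective curve to $Z$ which passes through $z$ and factors through every $Z_n$.
\end{theorem}

The curves which keep the Seshadri constants small may have large degree and large multiplicity. We first replace them by curves of bounded degree.

\begin{lemma}\label{bounded}
In the situation of Theorem \ref{seshadri}, there is an integer $b$ such that each $Z_n$ contains an integral curve through $z_n$ of $H$-degree at most $b$.
\end{lemma}

\begin{proof}
We may assume that $H$ is very ample. Choose a finite map $\rho: Z \to \mathbf{P}^d$ with $\rho^*\calO(1) = H$, and coordinates in which $\rho(z)$ belongs to $\mathbf{A}^d = \Spec(P)$. Let $\mathcal{B}_n$ be the direct image of $\calO_{Z_n}$ on $\mathbf{P}^d$. The direct image of $\calO_{Z_n}$ on $Z$ is isomorphic to its Frobenius pullback. So by Lemma \ref{vanishing}, there is an $r \geq 1$ such that every $\mathcal{B}_n$ is $r$-regular in the sense of Castelnuovo-Mumford.

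Choose an integer $R$ larger than every $\epsilon(H,z_n)$. Fix $n$, and choose an integral curve $C \subseteq Z_n$ with $H \cdot C < R \mult_{z_n} C$. A section of $H^r$ which vanishes to order $rR$ at $z_n$ must vanish on $C$. We can therefore choose a basis $s_1, \ldots, s_l$ of $\mathrm{H}^0(Z_n, H^r)$ such that $s_i|_C = 0$ for $i > N$, where $N$ is the length of $\calO_Z/\fm_z^{rR}$. Note that $N$ does not depend on $n$.

By regularity, the graded module $\bigoplus_{j \geq r} \mathrm{H}^0(\mathcal{B}_n(j))$ is generated by the $s_i$, and its relations are generated by linear ones. Dehomogenize, and regard the $s_i$ as elements of $B = \Gamma(\mathbf{A}^d, \mathcal{B}_n)$. As a $P$-module, $B$ is presented by relations $\sum a_i s_i = 0$ with $\deg a_i \leq 1$. We also have equations
$$ 1 = \sum_i c_i s_i, \qquad s_i s_j = \sum_h c_{ijh} s_h,$$
where the $c_i$ are constant and $\deg c_{ijh} \leq r$. These three kinds of relations present $B$ as a $P$-algebra, because the algebra that they define is spanned by the $s_i$ as a $P$-module.

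Let $W \subseteq \Spec(B)$ be the common zero locus of the $s_i$ with $i > N$. Then $W$ is cut out in $\mathbf{A}^{d+N}$ by equations of degree at most $r+1$. By B\'ezout's theorem, its irreducible components have degree at most $b = (r+1)^{d+N}$. The map $W \to \mathbf{A}^d$ is a finite linear projection, so the closures of these components in $Z_n$ have $H$-degree at most $b$. One of them contains $C$. Cutting it by general hyperplanes through $z$ gives the desired curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seshadri}]
Let $C_n$ be the normalization of the curve supplied by Lemma \ref{bounded}. Its image in $Z$ has bounded degree, and hence bounded geometric genus. Since $C_n$ is \'etale of degree at most $b$ over the normalization of that image, its genus is bounded as well. The maps $C_n \to Z$ therefore belong to a single family of nonconstant maps from smooth connected projective curves through $z$, with a parameter scheme $M$ of finite type.

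Let $M_n \subseteq M$ be the set of points whose geometric fiber lifts to $Z_n$. It is constructible. It is also stable under specialization, since a generic section of a finite \'etale cover of a normal scheme extends. The sets $M_n$ thus form a decreasing chain of nonempty closed subsets, and any closed point of their intersection has the required property.
\end{proof}

\subsection{Positivity of the Cotangent Bundle}

\begin{proposition}\label{cotangent}
Let $Y$ be a smooth projective variety with a line bundle $H$. Suppose that for every closed point $y$ there are positive integers $j$ and $t$, with $t/j$ arbitrarily large, and a point $y'$ over $y$ on a finite \'etale cover $Y'$, for which
$$\mathrm{H}^0(Y', H^j) \to H^j \otimes \calO_{Y'}/\fm_{y'}^{2t}$$
is surjective. Then $\Omega^1_Y \otimes \omega_Y$ is nef.
\end{proposition}

\begin{proof}
Let $\nu: C \to Y$ be a map from a smooth connected projective curve, and let $0 \to V \to \nu^*\Omega^1_Y \to Q \to 0$ be an exact sequence with $Q$ a line bundle. We must show that $\deg V + 2 \deg Q \geq 0$.

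Let $I$ be the ideal of the graph of $\nu$ in $C \times Y$, so that $I/I^2 = \nu^*\Omega^1_Y$. Let $J \subseteq I$ be the preimage of $V$. Let $\calG$ be the direct image of $H^j \otimes \calO_{C \times Y}/J^t$ on $C$. Choose $y \in \nu(C)$, and $j$ and $t$ as in the hypothesis. Since $I^{2t} \subseteq J^t$, the pullback of $\calG$ to a finite cover of $C$ is generically generated by global sections.

In suitable local coordinates, $I = (u_1, \ldots, u_d)$ and $J = (u_1, \ldots, u_{d-1}, u_d^2)$. Hence $\calG$ is a vector bundle, and $\deg \calG \geq 0$. It has a filtration with graded pieces
$$ \mathrm{Sym}^a(V) \otimes Q^{b} \otimes \nu^* H^j, \qquad a + \lfloor b/2 \rfloor < t.$$
Among the monomials outside $J^t$, the average exponent of $u_i$ is $t/(d+1) + o(t)$ for $i < d$, and $2t/(d+1) + o(t)$ for $i = d$. The slope of $\calG$ is therefore
$$ \frac{t}{d+1}(\deg V + 2\deg Q) + j \deg \nu^*H + o(t).$$
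Divide by $t$ and let $t/j$ tend to infinity.
\end{proof}

\begin{theorem}\label{large}
Let $X$ be a smooth projective variety over $k$ with large fundamental group: that is, every liftable map from a smooth connected projective curve to $X$ is constant. Then $\Omega^1_X \otimes \omega_X$ is nef. In particular, if $\omega_X$ is numerically trivial, then $\Omega^1_X$ is numerically flat.
\end{theorem}

\begin{proof}
Combine Theorem \ref{seshadri}, Remark \ref{separate}, and Proposition \ref{cotangent}.
\end{proof}

\section{The Shafarevich Field}\label{field}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

From now on, $X$ is a normal projective variety over $k$ with a splitting $\tau$, and we use Notation \ref{tower}. In \S\ref{shaf} we find a subfield $K \subseteq L$ over which all \'etale covers of $X$ are defined, and which is as small as possible. In \S\ref{restrict} we show that the splitting preserves $K$. In \S\ref{supply} we apply Theorem \ref{seshadri} to produce many functions with bounded poles.

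\subsection{Construction of the Field}\label{shaf}

\begin{definition}
A {\it contraction} of $X$ is a proper morphism of varieties $g: U \to T$, where $U \subseteq X$ is a dense open subset and $g_*\calO_U = \calO_T$. It is {\it admissible} if the fundamental group of its geometric generic fiber has finite image in $\pi_1(X)$.
\end{definition}

\begin{remark}\label{unibranch}
The generic fiber of a contraction is normal and geometrically connected. A geometric generic fiber $\Phi$ is therefore irreducible and geometrically unibranch. In particular, $\pi_1(\Phi)$ is a quotient of the absolute Galois group of the function field of $\Phi_{\mathrm{red}}$.
\end{remark}

\begin{construction}\label{minimal}
The identity map is an admissible contraction. Among all admissible contractions of all connected finite \'etale covers of $X$, choose one for which $m = \dim T$ is minimal, and replace $X$ by that cover. Some open normal subgroup of $\pi_1(X)$ meets the finite image of the fiber trivially. After passing to the corresponding cover and taking a Stein factorization, we may assume that the geometric generic fiber of $g: U \to T$ is liftable.

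Let $K$ be the function field of $T$ and let $X_K$ be the generic fiber of $g$. Since $X$ is normal, the map $\pi_1(X_K) \to \pi_1(X)$ is surjective, and it factors through the absolute Galois group of $K$. We obtain finite Galois extensions $K_n/K$ with
$$L_n = L \otimes_K K_n, \qquad K_n = \mathrm{H}^0(X_K \times_X X_n, \calO).$$
In particular, $K_n$ is algebraically closed in $L_n$. We put $K_\infty = \bigcup K_n$.
\end{construction}

If $m = 0$, then $\pi_1(X)$ is trivial and Theorem \ref{reduction} holds with $Y$ a point. We assume henceforth that $m \geq 1$. The minimality of $m$ is used only through the following:

\begin{proposition}\label{nocurves}
Let $\kappa$ be an algebraically closed extension of $K$, and let $\Phi \subseteq X_\kappa$ be the corresponding fiber of $g$. Let $C$ be a smooth connected projective curve over $\kappa$ with a map to $X_\kappa$, such that $C \to X$ is liftable. If the image of $C$ meets $\Phi$, then it is contained in $\Phi$.
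\end{proposition}

We will use Campana's quotient theorem, in the form of \cite[Theorem IV.4.16]{KollarRC}, which holds in every characteristic. Let $B \leftarrow \calW \to X$ be maps of proper $k$-schemes, where $\calW \to B$ has geometrically connected fibers. Call two points of $X$ {\it equivalent} if they are joined by a chain of images of fibers. The theorem provides a contraction of $X$ whose fibers are equivalence classes, and in which equivalent points are joined by chains of bounded length. Because of this bound, the same description holds over every algebraically closed extension of $k$.

\begin{lemma}\label{spread}
Let $W$ be a normal projective variety over an algebraically closed extension of $k$, and let $W \to X$ be liftable. Then $W$ is a geometric fiber in a diagram $B \leftarrow \calW \to X$ of projective $k$-varieties, where all geometric fibers of $\calW \to B$ are connected and liftable.
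\end{lemma}

\begin{proof}
Descend $W$, its map to $X$, and a smooth point of $W$ to a finitely generated extension of $k$. Spread out to a diagram $B \leftarrow \calW \to X$ of normal projective varieties. After modifying $B$ and normalizing the main component of the pullback of $\calW$, the marked point extends to a section $\sigma$. The fibers are geometrically connected by Zariski's connectedness theorem. The torsor $P = \calW \times_X X_n$ is trivial on the geometric generic fiber. On the generic fiber, it is therefore isomorphic to the pullback of $\sigma^*P$. Since $\calW$ is normal, this isomorphism extends to $\calW$. Hence $P$ is trivial on every geometric fiber.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nocurves}]
Apply Lemma \ref{spread} to $C$ and to the normalization of $\Phi_{\mathrm{red}}$. Let $g': U' \to T'$ be the quotient of $X$ by the disjoint union of the two resulting families.

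We claim that $g'$ is admissible. Let $\Phi'$ be a reduced geometric generic fiber, and let $E$ be its function field. A closed point $x$ of $\Phi'$ is joined to the generic point by a chain defined over a finitely generated extension $E'$ of $E$. Each link of the chain is geometrically connected and geometrically liftable. So the pullback of $X_n$ to the link comes from $\Spec(E')$, and if one $E'$-point of the link lifts to $X_n$, then all of them do. Since $x$ lifts, the generic point $\Spec(E') \to X$ lifts to every $X_n$. The absolute Galois group of $E'$ has open image in that of $E$, so the claim follows from Remark \ref{unibranch}.

By minimality, $\dim T' \geq m$. Now $\Phi$ lies in one equivalence class. Since $\Phi \to X$ is dominant, this class is a geometric generic fiber of $g'$. It is irreducible of dimension $\dim X - \dim T' \leq \dim \Phi$, so it equals $\Phi$ as a set. It also contains the image of $C$.
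\end{proof}

\subsection{Compatibility with the Splitting}\label{restrict}

\begin{proposition}\label{preserve}
For every $n$, we have $\tau_e(K_n^{1/q}) = K_n$. Moreover, the extension $L/K$ is separable.
\end{proposition}

\begin{proof}
An element $s \in K_n$ is regular on $X_K \times_X X_n$. So is $\tau_e(s^{1/q})$, which therefore lies in $K_n$. Surjectivity follows from $\tau_e(1) = 1$.

Since $K^{1/p}$ is a field, the $K$-bilinear form $\tau(ab)$ on $K^{1/p}$ is nondegenerate. Choose dual bases $\{a_i\}$ and $\{b_i\}$. If $\sum c_i a_i = 0$ with $c_i \in L$, then $c_j = \tau(b_j \sum c_i a_i) = 0$ for all $j$. Thus $L$ and $K^{1/p}$ are linearly disjoint over $K$.
\end{proof}

\subsection{Functions with Bounded Poles}\label{supply}

\begin{definition}
An effective Weil divisor $D$ on $X$ is {\it basic} if, at each point of codimension one, it is defined by an element of $K$. In this case, we put
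$$ S_n(D) = K_n \cap \mathrm{H}^0(X_n, \calO(D)), \qquad S(D) = \bigcup_n S_n(D).$$
We say that $D$ is {\it spanning} if it is basic and, for every $q$, the set $S(D)^{1/q}$ spans $K_\infty^{1/q}$ as a vector space over $K_\infty$.
\end{definition}

\begin{remark}\label{poles}
Let $D$ be basic. By Proposition \ref{preserve} and the linearity of $\tau_e$, we have
$$ \tau_e\big(S_n(jD)^{1/q}\big) \subseteq S_n(D) \qquad \text{for } j \leq q.$$
If $s \in S_0(D)$ is nonzero, then $D_s = D + \Div(s)$ is basic and $S(D_s) = s^{-1}S(D)$. So if $D$ is spanning, then so is $D_s$.
\end{remark}

\begin{proposition}\label{spanning}
There is a spanning divisor $D$ such that $S_0(D)$ contains a transcendence basis of $K$ over $k$.
\end{proposition}

\begin{proof}
Let $\overline T$ be a normal projective variety with function field $K$, let $\overline T_n$ be its normalization in $K_n$, and let $M$ be an effective very ample divisor on $\overline T$. The rational map $X \dashrightarrow \overline T$ is defined in codimension one. Let $D$ be the pullback of $M$. It is basic, and $\mathrm{H}^0(\overline T_n, \calO(jM)) \subseteq S_n(jD)$. In particular, $S_0(D)$ contains a transcendence basis.

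By Proposition \ref{preserve}, the scheme $X_K$ has a closed point which is separable over $K$, say of degree $d$. Let $Z \subseteq X \times \overline T$ be its closure, and put $Z_n = Z \times_X X_n$. Over a dense open subset of $\overline T$, the map $Z \to \overline T$ is finite \'etale and $Z_n = Z \times_{\overline T} \overline T_n$. Fix an ample divisor $H$ on $Z$. Since $M$ is big on $Z$, there is an integer $N$ for which $NM - H$ is linearly equivalent to an effective divisor $E$ on $Z$.

Extend scalars to an algebraic closure $\kappa$ of $k(Z)$, and let $z \in Z(\kappa)$ be the tautological point. Choose $z_n$ over $z$, with image $t_n \in \overline T_n(\kappa)$. By Proposition \ref{nocurves}, a curve through $z$ which lifts to every $Z_n$ has constant image in $\overline T_\kappa$. It is then constant, because $Z \to \overline T$ is \'etale at $z$. By Theorem \ref{seshadri}, the numbers $\epsilon(H, z_n)$ are unbounded.

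Let $C$ be an integral curve through $t_n$. Take its preimage in $Z_{n,\kappa}$ over the open set above, and let $C'$ be the union of the closures of the components through $z_n$. None of them lies over $E$, since $z \notin E$. Hence
$$ \epsilon(H,z_n) \mult_{t_n} C = \epsilon(H,z_n) \mult_{z_n} C' \leq H \cdot C' \leq N (M \cdot C') \leq Nd\, (M \cdot C).$$
So the numbers $\epsilon(M, t_n)$ are unbounded as well.

Given $q$, choose $n$ with $\epsilon(M, t_n) > mq$. The point $t_n$ is smooth. If $\fm$ is its maximal ideal, then $\fm^{mqq'}$ is contained in the ideal $\fm^{[qq']}$ generated by $qq'$th powers. By Remark \ref{separate}, for $q' \gg 0$ the sections of $\calO(q'M)$ surject onto its reduction modulo $\fm^{[qq']}$. In other words, they generate $F^{e+e'}_*\calO(q'M)$ at $t_n$. Generic generation descends from $\kappa$ to $k$, so
$$K_n = K_n^{qq'} \cdot S_n(q'D),$$
where the right side denotes the linear span. Take $q'$th roots and apply $\tau_{e'}$. By Proposition \ref{preserve} and Remark \ref{poles}, we obtain $K_n = K_n^q \cdot S_n(D)$. Since $K_\infty^{1/q} = K_\infty \otimes_{K_n} K_n^{1/q}$, the divisor $D$ is spanning.
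\end{proof}

\section{Discriminants}\label{disc}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

The field $K_\infty^{1/q}$ has dimension $q^m$ over $K_\infty$, and it carries the nondegenerate symmetric bilinear form $(a,b) \mapsto \tau_e(ab)$. For a tuple $\mathbf{s} = (s_1, \ldots, s_{q^m})$ of elements of $K_\infty$, we write
$$ \Gram_e(\mathbf{s}) = \det\big( \tau_e( (s_i s_j)^{1/q} ) \big).$$
A basic divisor $D$ is spanning if and only if, for every $e$, some tuple in $S(D)$ has nonzero Gram determinant. In this section we show that ``nonzero'' can be improved to ``invertible'' at a prescribed valuation.

\begin{notation}\label{valuation}
Let $v$ be the valuation of $L$ defined by a prime divisor on some normal projective model, and assume that $v$ is nontrivial on $K$. Let $w$ be an extension of $v$ to $L_\infty$. Since $v$ has a center on $X$ and the covers $X_n \to X$ are \'etale, $w$ takes values in $\Z$. We let $O \subseteq K_\infty$ denote the discrete valuation ring defined by $w$.
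\end{notation}

\begin{theorem}\label{selfdual}
Let $D$ be a spanning divisor with $S(D) \subseteq O$. Then, for every $e \geq 1$:
\begin{itemize}
\item[$(1)$] There is a tuple $\mathbf{s}$ in $S(D)$ for which $\Gram_e(\mathbf{s})$ is a unit of $O$.
\item[$(2)$] We have $\tau_e(t^{1/q}) \in O$ for all $j \geq 1$ and all $t \in S(jD)$.
\end{itemize}
\end{theorem}

\subsection{An Upper Bound}

The entries of a Gram matrix have poles bounded by $D$, so the obvious bound for the poles of its determinant is $q^m D$. The key point is that the true bound has a smaller order of magnitude.

\begin{lemma}\label{grampoles}
Let $D$ be basic and let $\mathbf{s}$ be a tuple in $S_n(D)$. Then $\Gram_e(\mathbf{s})$ belongs to $S_n(2q^{m-1}D)$.
\end{lemma}

\begin{proof}
Let $h \in K$ be a local equation for $D$ at a codimension one point $x \in X_n$. The functions $hs_i$ are regular at $x$, and hence so is $\Gram_e(h\mathbf{s})$. Multiplication by $h^{1/q}$ on the purely inseparable extension $K_n^{1/q}$ of $K_n$ has determinant $(h^{1/q})^{q^m} = h^{q^{m-1}}$. Therefore $\Gram_e(h\mathbf{s}) = h^{2q^{m-1}} \Gram_e(\mathbf{s})$.
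\end{proof}

\begin{lemma}\label{grambound}
Let $D$ be spanning. There is a constant $c$, independent of $e$, such that $w(\Gram_e(\mathbf{s})) \leq c\,q^{m-1}$ for some tuple $\mathbf{s}$ in $S(D)$.
\end{lemma}

\begin{proof}
There is a constant $c_0$ such that $v(t) \leq c_0 j$ for every nonzero $t \in \mathrm{H}^0(X, \calO(jD))$. To see this, choose an effective Cartier divisor $D' \geq D$ and a normal projective model dominating $X$ on which $v$ is a prime divisor. On this model, $\Div(t) + jD'$ is effective and its degree is proportional to $j$.

Choose $n$ and a tuple $\mathbf{s}$ in $S_n(D)$ with $\Delta = \Gram_e(\mathbf{s}) \neq 0$, and put $G = \Gal(L_n/L)$. By Lemma \ref{grampoles}, the norm $\prod_{\sigma \in G} \sigma(\Delta)$ is a section of $\calO_X(2|G|q^{m-1}D)$. Hence $w(\sigma(\Delta)) \leq 2c_0q^{m-1}$ for some $\sigma \in G$. Finally, $\sigma(\Delta) = \Gram_e(\sigma \mathbf{s})$, and $\sigma\mathbf{s}$ is again a tuple in $S_n(D)$.
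\end{proof}

\subsection{Self-Duality}

For an $O$-lattice $\Lambda \subseteq K_\infty^{1/q}$, let $\Lambda^\vee$ be the dual lattice, and let $\delta(\Lambda)$ be the valuation of the determinant of the bilinear form in a basis of $\Lambda$. Then $\delta(\Lambda^\vee) = -\delta(\Lambda)$. If $\Lambda \subseteq \Lambda'$, then $\delta(\Lambda) \geq \delta(\Lambda')$, with equality only when $\Lambda = \Lambda'$.

\begin{notation}
Let $D$ be as in Theorem \ref{selfdual}. We let $\Lambda_e \subseteq K_\infty^{1/q}$ denote the $O$-module generated by $S(D)^{1/q}$. By Remark \ref{poles}, the bilinear form takes values in $O$ on $\Lambda_e$. Since $\Lambda_e$ contains a basis of $K_\infty^{1/q}$, it is a lattice, and $\Lambda_e \subseteq \Lambda_e^\vee$. Put $\delta_e = \delta(\Lambda_e)$. Lemma \ref{grambound} gives
\begin{equation}\label{range}
0 \leq \delta_e \leq c\,q^{m-1}.
\end{equation}
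\end{notation}

A failure of self-duality at one level is repeated many times at every higher level:

\begin{lemma}\label{amplify}
For all $e, e' \geq 1$, we have $q'^{\,m} \delta_e \leq \delta_{e+e'} + q^{m-1}\delta_{e'}$.
\end{lemma}

\begin{proof}
Put $r = q'^{\,m}$. Choose $s_1, \ldots, s_r \in S(D)$ whose $q'$th roots form an $O$-basis of $\Lambda_{e'}$. The elements $x_i = s_i^{1/qq'}$ then form a basis of $K_\infty^{1/qq'}$ over $K_\infty^{1/q}$. Consider the lattice
$$ N = \bigoplus_{i=1}^r \Lambda_e^\vee \, x_i \subseteq K_\infty^{1/qq'}.$$
For $b \in \Lambda_e^\vee$ and $s \in S(D)$, formula \eqref{iterate} gives
$$ \tau_{e+e'}\big(b\, x_i\, s^{1/qq'}\big) = \tau_e\Big( b \cdot \tau_{e'}\big((s_i s)^{1/q'}\big)^{1/q} \Big).$$
This lies in $O$, because $\tau_{e'}((s_i s)^{1/q'}) \in S(D)$ by Remark \ref{poles}. Hence $N \subseteq \Lambda_{e+e'}^\vee$, and $\delta(N) \geq -\delta_{e+e'}$.

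We now compute $\delta(N)$. Put $\gamma_{ij} = \tau_{e'}((s_is_j)^{1/q'})$ and $\Gamma = (\gamma_{ij}^{1/q})$. In the basis $\{x_i\}$, the bilinear form on $K_\infty^{1/qq'} \simeq (K_\infty^{1/q})^r$ is $(a,b) \mapsto \tau_e(a^{T}\Gamma b)$. It is thus the orthogonal sum of $r$ copies of the form on $K_\infty^{1/q}$, composed with the endomorphism $\Gamma$. The determinant of $\Gamma$ over $K_\infty$ is the norm of $\det(\gamma_{ij})^{1/q}$, which is $\det(\gamma_{ij})^{q^{m-1}}$. It follows that
$$\delta(N) = -r\delta_e + q^{m-1}\delta_{e'}.$$
Combining the two statements about $\delta(N)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selfdual}]
By Lemma \ref{amplify} and \eqref{range}, we have $0 \leq \delta_e \leq 2c\,q^{m-1}/q'$ for every $q'$. Hence $\delta_e = 0$ and $\Lambda_e = \Lambda_e^\vee$, for every $e$. Choosing an $O$-basis of $\Lambda_e$ among its generators proves $(1)$.

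To prove $(2)$, let $t \in S(jD)$ and choose $q'$ with $qq' > j$. By Remark \ref{poles}, we have $\tau_{e+e'}((ts)^{1/qq'}) \in S(D) \subseteq O$ for all $s \in S(D)$. So $t^{1/qq'}$ belongs to $\Lambda_{e+e'}^\vee = \Lambda_{e+e'}$. Raising to the power $q'$ gives $t^{1/q} \in \Lambda_e$. Since $1 \in \Lambda_e$, we conclude that $\tau_e(t^{1/q}) \in O$.
\end{proof}

\section{The Shafarevich Morphism}\label{final}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

We now prove Theorem \ref{reduction}. We define a projective model $Y$ of $K$ in \S\ref{model}, determine its local structure in \S\ref{smooth}, and show in \S\ref{conclude} that $X$ maps to it. Fix a divisor $D$ as in Proposition \ref{spanning}.

\subsection{Construction of the Target}\label{model}

\begin{lemma}\label{stable}
After replacing $X$ and $K$ by $X_{n_0}$ and $K_{n_0}$ for some $n_0$, the following holds: for every $n$, the sets $S_n(D)^{1/p}$ and $S_0(D)^{1/p}$ generate the same $\calO_{X_n}$-submodule of $\calO_{X_n}(D)^{1/p}$.
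\end{lemma}

\begin{proof}
The submodule generated by $S_n(D)^{1/p}$ is Galois stable, so it descends to a subsheaf of the coherent sheaf $\calO_X(D)^{1/p}$. These subsheaves increase with $n$. Choose $n_0$ beyond which they are constant.
\end{proof}

We make this replacement. It does not change $K_\infty$, $L_\infty$, or $S(D)$, so \S\ref{disc} still applies.

\begin{construction}
The finite-dimensional space $S_0(D)$ defines a rational map from $X$ to a projective space. Let $Y_n$ be the normalization in $K_n$ of the closure of its image, and put $Y = Y_0$. These are normal projective varieties of dimension $m$, and the pullback $H$ of $\calO(1)$ is ample on each of them. For nonzero $s \in S_0(D)$, let $R_{n,s}$ be the integral closure of $k[S_0(D_s)]$ in $K_n$. The affine open subsets $\Spec(R_{n,s})$ cover $Y_n$.
\end{construction}

\begin{remark}\label{enough}
Every point $y \in Y$ other than the generic point is the center of a valuation $v$ as in Notation \ref{valuation}. Indeed, take a prime divisor over $y$ on the normalized blowup of $\overline{\{y\}}$, and then a prime divisor dominating it on a normal projective model of $L$. As $w$ runs over the extensions of $v$, its restriction to $K_n$ runs over all extensions of $v|_K$, because $\Gal(L_n/L) = \Gal(K_n/K)$. In particular, every prime divisor of $Y_n$ arises from some $w$.

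If $y \in \Spec(R_{0,s})$, then $S_0(D_s) \subseteq O$. Lemma \ref{stable} then gives $S(D_s) \subseteq O$, so Theorem \ref{selfdual} applies to $D_s$.
\end{remark}

\begin{lemma}\label{integral}
We have $S_n(D_s) \subseteq R_{n,s}$ and $\tau_e(R_{n,s}^{1/q}) \subseteq R_{n,s}$. In particular, $S_n(D) \subseteq \mathrm{H}^0(Y_n, H)$, and $\tau$ restricts to a splitting of $Y_n$.
\end{lemma}

\begin{proof}
Since $R_{n,s}$ is normal, both inclusions can be checked at its prime divisors. The first follows from Remark \ref{enough}. An element of $R_{n,s}$ is regular on $X_n$ away from $D_s$, so it belongs to $S_n(jD_s)$ for some $j$. The second inclusion therefore follows from Theorem \ref{selfdual}$(2)$.
\end{proof}

\subsection{Smoothness and Flatness}\label{smooth}

\begin{proposition}\label{structure}
The varieties $Y_n$ have the following properties:
\begin{itemize}
\item[$(1)$] The variety $Y$ is smooth, and $\omega_Y^{p-1}$ is trivial.
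\item[$(2)$] Each map $Y_n \to Y$ is \'etale.
\item[$(3)$] For every closed point $y \in Y$ and every $q$, there are an integer $n$ and a point $y' \in Y_n$ over $y$ such that $\mathrm{H}^0(Y_n, H) \to H \otimes \calO_{Y_n}/\fm_{y'}^q$ is surjective.
\item[$(4)$] The bundle $\Omega^1_Y$ is numerically flat.
\end{itemize}
\end{proposition}

\begin{proof}
We begin with the following observation:
\begin{itemize}
\item[$(\ast)$] Let $a_1, \ldots, a_{q^m}$ and $b_1, \ldots, b_{q^m}$ be elements of a local ring $R$ of $Y_n$. If the matrix $\big(\tau_e((a_ib_j)^{1/q})\big)$ is invertible over $R$, then the elements $a_i^{1/q}$ form an $R$-basis of $R^{1/q}$.
\end{itemize}
Indeed, they form a $K_n$-basis of $K_n^{1/q}$. The coordinates of $t^{1/q}$ are obtained by applying the inverse matrix to the elements $\tau_e((tb_j)^{1/q})$. For $t \in R$, these lie in $R$ by Lemma \ref{integral}.

Fix a closed point $y \in \Spec(R_{0,s})$, and choose $v$ and $w$ centered at $y$. Theorem \ref{selfdual}$(1)$ supplies a tuple in some $S_n(D_s)$ whose Gram determinant is a unit at the center $y' \in Y_n$ of $w$. By $(\ast)$, this tuple spans $\calO_{Y_n}/\fm_{y'}^{[q]}$ over $k$. This proves $(3)$, since $\fm_{y'}^{[q]} \subseteq \fm_{y'}^q$.

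Now take $q = p$. By Lemma \ref{stable}, the $p$th roots of the members of our tuple are linear combinations of elements of $S_0(D_s)^{1/p}$, with $w$-integral coefficients in $L_\infty$. The map $\tau$ is $L_\infty$-linear. By the Cauchy-Binet formula, there are therefore elements $a_i, b_j \in S_0(D_s)$ such that $\det\big(\tau((a_ib_j)^{1/p})\big)$ is a unit at $y$. By $(\ast)$, the elements $a_i^{1/p}$ form a basis of $R^{1/p}$ over $R$ for {\em every} local ring $R$ of {\em every} $Y_n$ at a point over $y$.

Taking $n = 0$, we see that the Frobenius map of $Y$ is flat, so $Y$ is smooth by Kunz's theorem \cite{Kunz}. We also see that the pairing $\tau(ab)$ on $F_*\calO_Y$ is perfect. So $\tau$ generates the $F_*\calO_Y$-module $\mathcal{H}om(F_*\calO_Y, \calO_Y) \simeq F_*\omega_Y^{1-p}$, which proves $(1)$.

For general $n$, we have $R = \sum R^p a_i$ with $a_i \in \calO_{Y,y}$. Hence $\Omega^1_{Y_n/Y} = 0$. A finite unramified surjection from a variety to a smooth variety is \'etale, which proves $(2)$. Finally, $(4)$ follows from $(1)$, $(2)$, $(3)$, and Proposition \ref{cotangent}.
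\end{proof}

\subsection{Proof of the Main Theorem}\label{conclude}

\begin{proof}[Proof of Theorem \ref{reduction}]
Assertion $(a)$ follows from Lemma \ref{integral} and Proposition \ref{structure}. We next show that the rational map $f: X \dashrightarrow Y$ is a morphism. Let $\Gamma$ be the normalization of its graph. If $f$ is not a morphism, then by Zariski's main theorem there is a smooth connected projective curve $C$ and a map $C \to \Gamma$ which is constant in $X$ and nonconstant in $Y$. This map lifts to $\Gamma \times_X X_n$. The latter is a normal variety with function field $L_n \supseteq K_n$, so it maps to $Y_n$. Hence $C \to Y$ lifts to every $Y_n$.

Fix a closed point $x \in C$ with image $y \in Y$. Given $q$, choose $n$ and $y'$ as in Proposition \ref{structure}$(3)$. Since $Y_n \to Y$ is Galois, we can choose the lift so that it takes $x$ to $y'$. Let $u \in \fm_{y'}$ be an element whose pullback to $C$ has the smallest possible order $\mu \geq 1$ at $x$. In a local trivialization, some section of $H$ on $Y_n$ is congruent to $u^{q-1}$ modulo $\fm_{y'}^q$. Its pullback to $C$ vanishes at $x$ to order exactly $(q-1)\mu$. So $H$ has degree at least $q-1$ on $C$, for every $q$. This is a contradiction, and $f$ is a morphism.

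Since $Y$ is normal and $K$ is algebraically closed in $L$, we have $f_*\calO_X = \calO_Y$. In particular, $\pi_1(X) \to \pi_1(Y)$ is surjective. By Proposition \ref{structure}$(2)$, the scheme $X \times_Y Y_n$ is finite \'etale over $X$. Its generic fiber is $\Spec(L \otimes_K K_n) = \Spec(L_n)$, so it is isomorphic to $X_n$. Since the covers $X_n$ are cofinal, $\pi_1(X) \to \pi_1(Y)$ is also injective.
\end{proof}

\end{document}
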